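\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\CP}{\mathrm{C_P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\title{Dimension-free entropy jumps and Poincar\'e constants\\ in the central limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an isotropic random vector with Poincar\'e constant $R$, we prove that the relative entropy and Fisher information of the normalized sum of $n$ independent copies are at most $2R/(2R+n-1)$ times those of one summand. Thus the one-dimensional estimate of Artstein, Ball, Barthe and Naor and of Johnson and Barron holds in every dimension, with the same constant and without log-concavity. We also prove that the Poincar\'e constant of the sum is at most $1+2(R-1)/(n+1)$. This is the rate conjectured by Courtade, and the factor is optimal. Applications concern the stability of the Shannon--Stam inequality and sums of log-concave vectors. The proofs rest on the Ornstein--Uhlenbeck flow, Stein kernels and the Hoeffding decomposition.
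\end{abstract}

\section{Introduction and main results}

Let $\gamma$ be the standard Gaussian measure on $\R^d$. The Shannon--Stam inequality asserts that, for independent centered random vectors $X_1,X_2$ and $\lambda\in[0,1]$,
\begin{equation}\label{eq.stam}
\HH\big(\sqrt\lambda\,X_1+\sqrt{1-\lambda}\,X_2\big)\le\lambda\,\HH(X_1)+(1-\lambda)\,\HH(X_2).
\end{equation}
The Blachman--Stam inequality is the same statement for $\II$. Here, if $X$ has law $f\,d\gamma$,
$$
\HH(X)=\int_{\R^d}f\log f\,d\gamma
\qquad\text{and}\qquad
\II(X)=\int_{\R^d}\frac{|\nabla f|^2}{f}\,d\gamma
$$
are its relative entropy and relative Fisher information. Both are $+\infty$ if there is no density, and $\II(X)=+\infty$ unless $\sqrt f\in W^{1,2}(\gamma)$.

Call $X$ isotropic if it is centered with covariance $\Id$. For independent $X_1,\dots,X_n$, set
$$
S_n=\frac{X_1+\cdots+X_n}{\sqrt n}.
$$
If the $X_i$ are copies of an isotropic $X$ of finite entropy, then $\HH(S_2)\le\HH(X)$ by \eqref{eq.stam}, and $\HH(S_n)\to0$ by Barron's theorem \cite{Ba}. The \emph{entropy jump} problem asks when a fixed fraction of $\HH(X)$ is lost in passing to $S_2$, and how fast $\HH(S_n)/\HH(X)$ decays. The usual hypothesis is a bound on the Poincar\'e constant $\CP(X)$, the least $R$ such that
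\begin{equation}\label{eq.poincare}
\Var g(X)\le R\;\E|\nabla g(X)|^2
\end{equation}
for all smooth $g$. Linear functions show that $\CP(X)\ge1$ when $X$ is isotropic. Under \eqref{eq.poincare}, the problem was solved on the real line in 2003--2004 \cite{BBN,ABBN,JB}. The extensions to $\R^d$ obtained since then either assume more structure, such as log-concavity, or have constants that deteriorate with $d$.

\medskip

Our first theorem removes both restrictions.

\begin{theorem}\label{thm.jump}
Let $X_1,\dots,X_n$ be independent isotropic random vectors in $\R^d$ with $\CP(X_i)\le R$. Then
$$
\HH(S_n)\le\frac{2R}{2R+n-1}\cdot\frac1n\sum_{i=1}^n\HH(X_i),
$$
and the same inequality holds with $\II$ in place of $\HH$.
\end{theorem}

For two copies of a vector $X$ of finite entropy, this is the jump
$$
\HH(X)-\HH(S_2)\ge\frac{\HH(X)}{2R+1}.
$$
The factor $2R/(2R+n-1)$ is optimal up to a numerical constant, simultaneously for all $n$, $d$ and $R\ge3$ (Remark~\ref{rmk.sharp}). Weighted sums are treated in Remark~\ref{rmk.weights}.

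For $d=1$ and identical laws, Theorem~\ref{thm.jump} is due to Artstein, Ball, Barthe and Naor \cite{ABBN} and to Johnson and Barron \cite{JB}. In higher dimension, Ball and Nguyen \cite{BN} proved a jump of order $1/R$ for log-concave vectors; see also \cite{EM,Bi}. Iterating such a jump gives only a rate $n^{-c/R}$. Without log-concavity, Courtade, Fathi and Pananjady \cite{CFP} obtained
\begin{equation}\label{eq.cfp}
\HH(S_n)\le\frac{d(R-1)}{2n}\log\Big(1+\frac{n\,\II(X)}{d(R-1)}\Big).
\end{equation}
The closest result is that of Deng, Wang and Xu \cite{DWX}. They extended the method of \cite{JB} and reached the factor $2dR/(2dR+n-1)$, which becomes small only when $n\gg dR$.

For isotropic log-concave $X$, Maitre \cite{Ma}, improving on \cite{EMZ}, recently showed that
$$
\HH(S_n)\le\frac Cn\min\big(1+\log^2(ed)\,\HH(X),\,d\big),
$$
and raised the problem of removing the logarithm and the additive term. By the recent solution of the Kannan--Lov\'asz--Simonovits conjecture (\cite[Theorem 1.1]{BKL}, see also \cite{BK}), the Poincar\'e constants of isotropic log-concave vectors are bounded by a universal constant. Theorem~\ref{thm.jump} therefore settles this problem as well.

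\begin{corollary}\label{cor.logconcave}
There is a universal $C>0$ such that $\HH(S_n)\le\frac Cn\,\HH(X)$ whenever the $X_i$ are independent copies of an isotropic log-concave vector $X$.
\end{corollary}

The proof of Theorem~\ref{thm.jump} develops an idea of Fathi, Indrei and Ledoux \cite{FIL} from the stability theory of the logarithmic Sobolev inequality. Consider the Ornstein--Uhlenbeck flow
$$
X^t=e^{-t}X+\sqrt{1-e^{-2t}}\,G,
$$
where $G$ has law $\gamma$ and is independent of $X$. They observe that \eqref{eq.poincare} propagates,
\begin{equation}\label{eq.propagation}
\CP(X^t)\le R_t=1+e^{-2t}(R-1).
\end{equation}
Applying this inequality to the score of $X^t$, which brings in the Hessian of the log-density, they obtain for centered $X$
\begin{equation}\label{eq.fil}
\II(X^t)\le e^{-4t}\,\frac R{R_t}\,\II(X),
\end{equation}
and they integrate in $t$ to reach the entropy. We read \eqref{eq.fil} as an information jump for a sum with one Gaussian term, and carry out the same scheme with arbitrary summands. The Poincar\'e inequality is again applied to the score, now in dual form. The symmetry of the Hessian is what keeps the dimension out of the estimate.

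\bigskip

Our second theorem is the counterpart of \eqref{eq.propagation} for arbitrary summands. It requires neither a density nor finite entropy.

\begin{theorem}\label{thm.poincare}
Let $X_1,\dots,X_n$ be independent isotropic random vectors in $\R^d$ with $\CP(X_i)\le R$. Then
$$
\CP(S_n)\le1+\frac2{n+1}\,(R-1).
$$
\end{theorem}

For each $n$, the factor $2/(n+1)$ is the smallest one valid for all $d$ and $R$, even for identical laws. It is also asymptotically optimal as $n\to\infty$ for each fixed $R>1$ (Remark~\ref{rmk.sphere}).

Convergence of $\CP(S_n)$ to $1$ was proved by Johnson \cite{Jo} on the line, under finite Fisher information. A rate $1/n$ is stated there, but Courtade \cite[Section 2.2]{Co} pointed out that the argument yields $1/\log n$. Courtade proved the rate $1/\log n$ in all dimensions without the Fisher information assumption, and put forward $1/n$ as the conjectural optimal rate. Theorem~\ref{thm.poincare} confirms this conjecture.

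\medskip

Section~\ref{S2} contains the proofs of the two theorems. In Section~\ref{S3} the argument is iterated, which identifies the leading term of $\HH(S_n)$ uniformly in the dimension and removes the logarithm from \eqref{eq.cfp}. Section~\ref{S4} deals with summands of different covariances and with log-concave vectors. The result of \cite{BKL} is used only in Corollaries~\ref{cor.logconcave} and~\ref{cor.expansion}.

\section{Proofs of Theorems~\ref{thm.jump} and~\ref{thm.poincare}}\label{S2}

The proof of Theorem~\ref{thm.jump} uses the Stein kernel constructed in \cite{CFP}. Bounding the information of a sum by a projection or a variational principle goes back to \cite{BBN,ABBN,JB}. The representation of a score through the product of a Stein kernel and an independent Gaussian vector is due to Nourdin, Peccati and Swan \cite{NPS}. We set up these tools for general weights and covariances, since they will be needed again later.

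\paragraph{Regularization.}
Let $g$ be smooth with $\nabla g(X)\in L^2$, and let $0\le\eta\le1$ be a smooth compactly supported function equal to $1$ near the origin. The functions $g_k(x)=\eta(x/k^2)\,k\tanh(g(x)/k)$ belong to $C_c^\infty$, and
\begin{equation}\label{eq.approx}
|g_k|\le|g|,\qquad g_k\to g\ \text{pointwise},\qquad \nabla g_k(X)\to\nabla g(X)\ \text{in }L^2.
\end{equation}
By Fatou's lemma it is thus enough to check \eqref{eq.poincare} on $C_c^\infty$, and \eqref{eq.poincare} forces $g(X)\in L^2$ whenever $\nabla g(X)\in L^2$. In particular it implies that all moments of $X$ are finite.

We use the following standard facts about a vector $X$ with finite second moment (see \cite{Ba,BGL}). For $t>0$, $X^t$ has a smooth positive density and finite Fisher information. Moreover, in $[0,\infty]$,
\begin{equation}\label{eq.debruijn}
\II(X)=\lim_{t\downarrow0}\II(X^t),\qquad\HH(X)=\int_0^\infty\II(X^t)\,dt.
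\end{equation}
The flow preserves centering and isotropy. By \eqref{eq.propagation} it preserves the condition $\CP\le R$ when $R\ge1$. If $S=\sum a_iX_i$ with $\sum a_i^2=1$, and the $X_i$ evolve with independent noises, then $\sum a_iX_i^t$ has the law of $S^t$.

It therefore suffices to prove our inequalities for $\II$, and for summands of the form $X_i^t$ with $t>0$. Letting $t\downarrow0$ gives the general case, and integrating in $t$ gives the inequality for $\HH$. In all proofs concerning $\HH$ and $\II$, the summands are assumed to be regularized in this way.

\paragraph{The Poincar\'e inequality and the score.}
Let $X$ be centered, with covariance $\Sigma$, density $p$ and $\CP(X)\le R$. Put
$$
\rho=-\nabla\log p(X),\qquad J=\E[\rho\rho^\top].
$$
Integration by parts and \eqref{eq.approx} give $\E[g(X)\rho]=\E\nabla g(X)$ for every smooth $g$ with $\nabla g(X)\in L^2$. Hence $\E\rho=0$ and $\E[X\rho^\top]=\Id$. It follows that $J$ is invertible and
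$$
\II(X)=\E|\rho-X|^2=\tr J-2d+\tr\Sigma.
$$

Let $\mathcal G$ be the closure in $L^2(p)$ of the gradients of such functions $g$. If $u\in L^2(p)$ has mean zero, \eqref{eq.poincare} shows that $\nabla g\mapsto\E[ug]$ is a linear form of norm at most $(R\,\E u^2)^{1/2}$. The Riesz theorem gives a unique $\T u\in\mathcal G$, linear in $u$, such that
\begin{equation}\label{eq.riesz}
\E[\T u\cdot\nabla g]=\E[ug]\quad\text{for all such }g,\qquad\E|\T u|^2\le R\,\E u^2.
\end{equation}
Taking $g$ linear gives $\E\,\T u=\E[uX]$. Uniqueness gives $\T(b\cdot\rho)=b$ for $b\in\R^d$.

Define the random matrix $\tau$ by $\tau\theta=\T(\theta\cdot X)$ for $\theta\in\R^d$. Then $\E\tau=\Sigma$, and we set
$$
\sigma=\tau-\Sigma,\qquad B=\E[\sigma^\top\sigma].
$$
Applied to $u=\theta\cdot X-b\cdot\rho$, the bound in \eqref{eq.riesz} reads
$$
\theta\cdot B\theta+|\Sigma\theta-b|^2\le R\,\big(\theta\cdot\Sigma\theta-2\,\theta\cdot b+b\cdot Jb\big).
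$$
The choice $b=J^{-1}\theta$ yields the matrix inequality
\begin{equation}\label{eq.key}
0\le B\le R\,(\Sigma-J^{-1}).
\end{equation}
If $X$ is isotropic, the choice $b=0$ and \eqref{eq.key} give respectively
\begin{equation}\label{eq.iso}
B\le(R-1)\,\Id,\qquad\tr(BJ)\le R\,\II(X).
\end{equation}

\paragraph{Representing the score of a sum.}
Let $S=\sum a_iX_i$, where $\sum a_i^2=1$ and the $X_i$ are independent and as above. The objects attached to $X_i$ carry the index $i$. Fix $\psi\in C_c^\infty(\R^d)$. For a random vector $Z$ and a random matrix $M$, write
$$
\langle Z\rangle=\E\big[Z\cdot\nabla\psi(S)\big],\qquad\Lambda(M)=\E\tr\big(M\Hess\psi(S)\big).
$$
If $M$ is a square-integrable function of $(X_j)_{j\ne i}$, then
\begin{equation}\label{eq.rules}
\langle M\rho_i\rangle=a_i\,\Lambda(M),\qquad\langle M^\top X_i\rangle=a_i\,\Lambda(\tau_iM).
\end{equation}
To see this, condition on $(X_j)_{j\ne i}$. The first identity is integration by parts in $X_i$. For the second, \eqref{eq.riesz} gives
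$$
\sum_k\E\big[(Me_k\cdot X_i)\,\partial_k\psi(S)\big]=a_i\sum_{k,l}\E\big[(\tau_iM)_{lk}\,\partial_l\partial_k\psi(S)\big],
$$
and the Hessian is symmetric.

Let $\LL\psi=\Delta\psi-x\cdot\nabla\psi$. We say that $Z\in L^2$ \emph{represents} $S$ if $\langle Z\rangle=\E\LL\psi(S)$ for all $\psi\in C_c^\infty$. In that case
\begin{equation}\label{eq.dual}
\II(S)\le\E|Z|^2.
\end{equation}
Indeed, if $S$ has law $e^{-v}d\gamma$, then $\E\LL\psi(S)=\E[\nabla v(S)\cdot\nabla\psi(S)]$. Letting $\nabla\psi\to\nabla v$ as in \eqref{eq.approx}, we get $\II(S)=\E|\nabla v(S)|^2=\E[Z\cdot\nabla v(S)]$. The Cauchy--Schwarz inequality gives \eqref{eq.dual}.

\begin{proof}[Proof of Theorem~\ref{thm.jump}]
Assume $n\ge2$. Take $a_i=n^{-1/2}$ and put $\bar\II=\frac1n\sum_i\II(X_i)$. By \eqref{eq.rules},
\begin{equation}\label{eq.generator}
\E\LL\psi(S_n)=\Lambda(\Id)-\frac1n\sum_i\Lambda(\tau_i)=-\frac1n\sum_i\Lambda(\sigma_i).
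\end{equation}
The same identities give, for $j\ne i$,
$$
\langle\rho_i-X_i\rangle=-n^{-1/2}\Lambda(\sigma_i),\qquad\langle\sigma_i\rho_j\rangle=n^{-1/2}\Lambda(\sigma_i).
$$
Thus each of the vectors
$$
Z_1=\frac1{\sqrt n}\sum_i(\rho_i-X_i),\qquad
Z_2=-\frac1{\sqrt n\,(n-1)}\sum_{i<j}(\sigma_i\rho_j+\sigma_j\rho_i)
$$
represents $S_n$. Every term in these two sums is centered in each of the variables on which it depends, so all the terms are mutually orthogonal. In particular $\E[Z_1\cdot Z_2]=0$ and $\E|Z_1|^2=\bar\II$.

By independence, $\E|\sigma_i\rho_j|^2=\tr(B_iJ_j)$. The matrices $J_i^{-1}J_j$ and $J_j^{-1}J_i$ are inverse to each other and have positive eigenvalues, so
\begin{equation}\label{eq.amgm}
\tr\big(J_i^{-1}J_j+J_j^{-1}J_i\big)\ge2d.
\end{equation}
Together with \eqref{eq.key}, this gives
$$
\E|\sigma_i\rho_j+\sigma_j\rho_i|^2\le2\tr(B_iJ_j+B_jJ_i)\le2R\,(\tr J_i+\tr J_j-2d)=2R\,\big(\II(X_i)+\II(X_j)\big).
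$$
Summing over pairs, we obtain $\E|Z_2|^2\le2R\,\bar\II/(n-1)$. By \eqref{eq.dual} applied to $sZ_1+(1-s)Z_2$,
$$
\II(S_n)\le\Big(s^2+(1-s)^2\frac{2R}{n-1}\Big)\,\bar\II.
$$
For $s=2R/(2R+n-1)$ the bracket equals $s$. This proves the inequality for $\II$, and \eqref{eq.debruijn} gives the one for $\HH$.
\end{proof}

The kernel $\sigma$ need not be symmetric. Treating each coordinate of the score separately would produce $\sigma_i^\top\rho_j$, whose norm involves $\E[\sigma\sigma^\top]$, and \eqref{eq.key} does not bound that matrix. Because we test only against gradients, we may use $\sigma_i\rho_j$ instead. For identical laws, the $J^{-1}$ of \eqref{eq.key} then cancels the covariance $J$ of the score.

\begin{remark}\label{rmk.weights}
Let the $X_i$ be copies of an isotropic $X$ with $\CP(X)\le R$, and let $S=\sum a_iX_i$. Put $w_i=a_i^2$ and $\alpha=\sum w_i^2$. By \eqref{eq.rules}, for each $\beta\in\R$ the vector
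$$
Z=\sum_i\big(1-\beta(1-w_i)\big)a_i(\rho_i-X_i)-\beta\sum_{i\ne j}w_ia_j\,\sigma_i\rho_j
$$
represents $S$. By orthogonality, \eqref{eq.iso}, and Jensen's inequality for the concave function $(1-w)(1+(2R-1)w)$,
\begin{align*}
\E|Z|^2&\le\II(X)\sum_iw_i\Big[\big(1-\beta(1-w_i)\big)^2+2R\beta^2w_i(1-w_i)\Big]\\
&\le\II(X)\Big[1-2\beta(1-\alpha)+\beta^2(1-\alpha)\big(1+(2R-1)\alpha\big)\Big].
\end{align*}
Optimizing in $\beta$ shows that $\II$ and $\HH$ contract by the factor $2R\alpha/(1+(2R-1)\alpha)$, the one found on the line in \cite{ABBN}.

The same $Z$ may be used for the two summands $X$ and $G$, with $w_1=e^{-2t}$. Then $\sigma_2=0$ and $\rho_2=G$, so only one cross term remains, and $\tr B\le R\,\II(X)$ since $J\ge\Id$. Optimizing in $\beta$ now returns exactly \eqref{eq.fil}.
\end{remark}

For Theorem~\ref{thm.poincare} we use the variance of the gradient to measure how far a function is from being affine, as in \cite{Jo,Co}. Instead of doubling the number of summands, we apply the resulting estimate to every component of the Hoeffding decomposition. That decomposition was used for the monotonicity of entropy in \cite{MB}.

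\begin{proof}[Proof of Theorem~\ref{thm.poincare}]
We may assume $r=R-1>0$. The first step is the following claim. If $X$ is isotropic with $\CP(X)\le R$, if $g$ is smooth with bounded gradient, and if $0<s\le1$, then
\begin{equation}\label{eq.refined}
\Var g(X)\le(1+rs)\Big(|m|^2+\frac Vs\Big),\qquad m=\E\nabla g(X),\quad V=\E|\nabla g(X)-m|^2.
\end{equation}
Write $\E[g(X)X]=m+e$, and let $w$ be the variance of $g(X)-(m+e)\cdot X$. By isotropy, \eqref{eq.poincare} for the function $g(x)-b\cdot x$ reads
$$
|m+e-b|^2+w\le R\,\big(|m-b|^2+V\big).
$$
Taking $b=m-e/r$ gives $|e|^2/r+w/R\le V$. Since $1+rs\ge sR$, it follows that
$$
\Var g(X)=|m+e|^2+w\le(1+rs)\Big(|m|^2+\frac{|e|^2}{rs}+\frac w{sR}\Big)\le(1+rs)\Big(|m|^2+\frac Vs\Big).
$$
This proves \eqref{eq.refined}.

For the second step, fix $f\in C_c^\infty(\R^d)$ and put $F=f(S_n)$ and $D=\nabla f(S_n)$. Let $\E_i$ denote integration in $X_i$. For $A\subset\{1,\dots,n\}$, set
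$$
F_A=\prod_{j\in A}(1-\E_j)\prod_{j\notin A}\E_j\,F,
$$
and define $D_A$ in the same way. These components are orthogonal, so that
$$
\Var F=\sum_{A\ne\emptyset}\E F_A^2,\qquad\E|D|^2=\sum_A\E|D_A|^2.
$$

Let $i\in A$. We have $\nabla_{x_i}(1-\E_i)F=n^{-1/2}D$. Writing $D=\E_iD+(1-\E_i)D$ and applying the remaining projections, we get
$$
\nabla_{x_i}F_A=n^{-1/2}\big(D_{A\setminus\{i\}}+D_A\big).
$$
Here $D_{A\setminus\{i\}}$ does not depend on $X_i$, while $\E_iD_A=0$ and $\E_iF_A=0$. Apply \eqref{eq.refined} in the variable $X_i$ and integrate in the others:
$$
\E F_A^2\le\frac{1+rs}n\Big(\E|D_{A\setminus\{i\}}|^2+\frac1s\,\E|D_A|^2\Big).
$$
Average over $i\in A$ and sum over $A\ne\emptyset$. A set of cardinality $k$ occurs $n-k$ times as $A\setminus\{i\}$, each time with weight $1/(k+1)$. Hence
$$
\Var F\le(1+rs)\sum_Ac_{|A|}\,\E|D_A|^2,
$$
where
$$
c_0=1,\qquad c_k=\frac1n\Big(\frac{n-k}{k+1}+\frac1s\Big)\quad(k\ge1).
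$$
For $s=2/(n+1)$ we have $c_k\le c_1=1$ for all $k\ge1$. Therefore $\Var F\le(1+rs)\,\E|D|^2$, as required.
\end{proof}

\begin{remark}\label{rmk.sphere}
We verify the optimality of Theorem~\ref{thm.poincare}. Write $R=1+c^2$ with $c>0$. Let $G$ be a standard normal variable, and let $U$ be independent of $G$ and uniform on the sphere of radius $\sqrt m$ in $\R^m$. Set
$$
X=\big(G,\,b(G)\,U\big),\qquad b(x)=\frac1z\Big(1+c\,m^{-1/4}\tanh(m^{-1/4}x)\Big),
$$
where $z\ge1$ is chosen so that $\E\,b(G)^2=1$. Then $X$ is isotropic in $\R^{1+m}$. Also $\sqrt m\,|b'|\le c$, and $b\to1$ uniformly as $m\to\infty$.

Denote points of $\R^{1+m}$ by $(x,y)$. The sphere has spectral gap $(m-1)/m$, so tensorization gives
$$
\Var f(X)\le\E\big(\partial_xf+b'(G)\,U\cdot\nabla_yf\big)^2+\frac m{m-1}\,\E\big[b(G)^2\,|\nabla_y^\perp f|^2\big],
$$
where $\nabla_y^\perp f$ is the component of $\nabla_yf$ orthogonal to $U$. By Cauchy--Schwarz in the first term, $\CP(X)\le1+c^2$ for large $m$.

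Now take $f(x,y)=x+s|y|^2/(2\sqrt m)$, for which $\E|\nabla f(S_n)|^2=1+s^2$. Under the law of $S_n$, the covariance of $x$ and $|y|^2/(2\sqrt m)$ is $\sqrt m\,\E[G\,b(G)^2]/(2\sqrt n)$, which tends to $c/\sqrt n$. The off-diagonal terms of $|y|^2$ alone contribute $2m(n-1)/n$ to its variance. Thus
$$
\liminf_{m\to\infty}\CP(S_n)\ge\frac1{1+s^2}\Big(1+\frac{2sc}{\sqrt n}+\frac{n-1}{2n}\,s^2\Big).
$$
For $s=2c\sqrt n/(n+1)$, the right-hand side is
$$
1+\frac{2(R-1)}{n+1}\cdot\frac1{1+s^2}.
$$
Both optimality claims follow, since $s\to0$ when $R\to1$ or $n\to\infty$.
\end{remark}

\section{Second order estimates via iterated kernels}\label{S3}

In this section the $X_i$ are independent copies of an isotropic vector $X$ with $\CP(X)\le R$. Theorem~\ref{thm.jump} used terms depending on one or two summands. Terms depending on more summands give finer information. Iterated Stein kernels were introduced by Fathi \cite{Fa} to obtain faster rates under moment conditions.

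Let $\kappa$ be the third moment tensor of $X$, and let $|\kappa|^2$ be the sum of the squares of its $d^3$ entries. We write $\kappa(x,y)=\E[(x\cdot X)(y\cdot X)\,X]\in\R^d$.

\begin{theorem}\label{thm.expansion}
For $n\ge3$,
$$
\frac{|\kappa|^2}{12\,(n-1+2R)}\le\HH(S_n)\le\frac{|\kappa|^2}{12\,(n-1)}+\frac{24R^2}{(n-1)(n-2)}\,\HH(X).
$$
The same holds for $\II$, with $12$ replaced by $2$. The lower bounds hold for all $n\ge1$.
\end{theorem}

For a fixed law, asymptotic expansions of $\HH(S_n)$ in powers of $1/n$ are due to Bobkov, Chistyakov and G\"otze \cite{BCG}, under moment assumptions. The point of Theorem~\ref{thm.expansion} is that the error is explicit and involves the law only through $R$ and $\HH(X)$; note that $|\kappa|^2\le24R\,\HH(X)$ by the case $n=1$.

Both proofs below use a consequence of \eqref{eq.dual}. Let $h_k(X_1,\dots,X_k)$, $k\le n$, be square-integrable vectors, each centered in every one of its variables. If $\E\LL\psi(S_n)=\sqrt n\sum_k\langle h_k\rangle$ for all $\psi$, then
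\begin{equation}\label{eq.ustat}
\II(S_n)\le n\sum_k\binom nk^{-1}\E|h_k|^2.
\end{equation}
Indeed, by exchangeability $\langle h_k\rangle$ is unchanged when $h_k$ is averaged over all ordered $k$-tuples of distinct summands. Averaging over the orderings of one index set does not increase the $L^2$ norm, and the terms attached to different sets are orthogonal.

\begin{proof}[Proof of Theorem~\ref{thm.expansion}]
The third moment tensor of $X^t$ is $e^{-3t}\kappa$, and $\int_0^\infty e^{-6t}dt=1/6$. By \eqref{eq.debruijn}, it is enough to treat $\II$.

For the lower bound, let $q(x)=\kappa(x,x)-\E\kappa(X,X)$. The divergence of $q$ is linear, so $q(S_n)$ is orthogonal to the score $\rho_{S_n}$. Hence
$$
\E\big[(S_n-\rho_{S_n})\cdot q(S_n)\big]=\E\big[S_n\cdot q(S_n)\big]=\frac{|\kappa|^2}{\sqrt n}.
$$
By \eqref{eq.poincare} for each coordinate, $\E|q(X)|^2\le4R|\kappa|^2$. Separating diagonal and off-diagonal terms gives
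$$
\E|q(S_n)|^2=\frac{\E|q(X)|^2+2(n-1)|\kappa|^2}n\le\frac{2(n-1+2R)}n\,|\kappa|^2.
$$
The lower bound follows by Cauchy--Schwarz.

For the upper bound, \eqref{eq.generator} and \eqref{eq.rules} give
\begin{equation}\label{eq.second}
\E\LL\psi(S_n)=-\Lambda(\sigma_1)=-\Lambda(\tau_2\sigma_1)+\Lambda(\sigma_2\sigma_1)
=\sqrt n\,\big\langle-\sigma_1^\top X_2+\sigma_2\sigma_1\rho_3\big\rangle.
\end{equation}
Split $\sigma=\ell(X)+\tilde\sigma$, where $\ell(x)=\E[(x\cdot X)\,\sigma]$. The entries of $\tilde\sigma$ are then orthogonal to affine functions. Applying \eqref{eq.riesz} to $u=\theta\cdot X$ and $g(z)=(x\cdot z)(y\cdot z)$ shows that
$$
\ell(x)^\top y+\ell(y)^\top x=\kappa(x,y).
$$
By exchangeability, $\langle\ell(X_1)^\top X_2\rangle=\frac12\langle\kappa(X_1,X_2)\rangle$.

To handle $\tilde\sigma$, define a matrix $N(x,y)$, linear in $y$, by
$$
N(x,y)\,\theta=\T(y\cdot\tilde\sigma\theta)(x),
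$$
and write $N=N(X_1,X_2)$. It is centered in $X_2$ by linearity. It is centered in $X_1$ because $\E\,\T u=\E[uX]$ vanishes for $u=y\cdot\tilde\sigma\theta$. By \eqref{eq.riesz} in the variable $X_1$, followed by \eqref{eq.rules},
$$
\langle\tilde\sigma_1^\top X_2\rangle=n^{-1/2}\Lambda(N)=\langle N\rho_3\rangle.
$$
Thus \eqref{eq.second} has the form required for \eqref{eq.ustat}, with
$$
h_2=-\tfrac12\,\kappa(X_1,X_2),\qquad h_3=(\sigma_2\sigma_1-N)\rho_3.
$$

We have $\E|h_2|^2=|\kappa|^2/4$. By \eqref{eq.riesz} and \eqref{eq.iso},
$$
\E|N\theta|^2\le R\,\E|\tilde\sigma\theta|^2\le R\,\theta\cdot B\theta,\qquad
\E|\sigma_2\sigma_1\theta|^2\le R\,\theta\cdot B\theta.
$$
Therefore $\E|h_3|^2\le4R\tr(BJ)\le4R^2\,\II(X)$. Substituting in \eqref{eq.ustat} gives the upper bound.
\end{proof}

\begin{remark}\label{rmk.sharp}
The lower bound shows that Theorem~\ref{thm.jump} has the right order. Let $Y=\xi|G|$, where $G$ is standard normal and $\xi$ is an independent Bernoulli variable of parameter $p\le1/2$. The Gaussian Poincar\'e inequality, applied to the odd extension of $g-g(0)$ from the half-line, gives
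$$
\Var g(Y)\le p\,\E\big(g(|G|)-g(0)\big)^2\le\E\,g'(Y)^2.
$$
Given $R\ge3$, choose $p$ so that $\Var Y=p-2p^2/\pi=1/R$. With $c=\sqrt{2/\pi}$,
$$
\E(Y-\E Y)^3=2cp-3cp^2+2c^3p^3\ge\frac{cp}2\ge\frac c{2R}.
$$
Let $X=\big(\sqrt R\,(Y-\E Y)+G'\big)/\sqrt2$, where $G'$ is a further independent standard normal variable. Then $X$ is isotropic, $\CP(X)\le R$, and $\kappa^2\ge R/(16\pi)$. Its differential entropy is at least that of $G'/\sqrt2$, so $\HH(X)\le\frac12\log2$. Theorem~\ref{thm.expansion} now gives, for every $n$,
$$
\HH(S_n)\ge\frac1{420}\cdot\frac{2R}{2R+n-1}\,\HH(X).
$$
Products of this law give the same ratio in every dimension.
\end{remark}

If the step \eqref{eq.second} is repeated about $n/(2R)$ times, the dependence on the initial entropy becomes exponentially small.

\begin{theorem}\label{thm.forget}
For $n\ge2$,
$$
\HH(S_n)\le\frac{2d(R-1)+16R\,2^{-n/(2R)}\,\HH(X)}{n-1}.
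$$
The same holds for $\II$, with $2d(R-1)$ replaced by $4d(R-1)$.
\end{theorem}

Compared with \eqref{eq.cfp}, the factor $\log n$ has disappeared, and finite entropy replaces finite Fisher information.

\begin{proof}
Put $r=R-1$ and $M_k=\sigma_k\cdots\sigma_1$. By \eqref{eq.rules}, for $k<n$,
$$
\Lambda(M_k)+\Lambda(M_{k+1})=\sqrt n\,\langle M_k^\top X_{k+1}\rangle,\qquad
\Lambda(M_k)=\sqrt n\,\langle M_k\rho_{k+1}\rangle.
$$
Telescoping gives, for $1\le K<n$,
$$
\E\LL\psi(S_n)=-\Lambda(M_1)=\sqrt n\,\Big\langle\sum_{k=1}^{K-1}(-1)^kM_k^\top X_{k+1}+(-1)^KM_K\rho_{K+1}\Big\rangle.
$$
By independence and \eqref{eq.iso}, $\E[M_k^\top M_k]\le r^{k-1}B$. Hence
$$
\E|M_k^\top X_{k+1}|^2\le d\,r^k,\qquad\E|M_K\rho_{K+1}|^2\le r^{K-1}R\,\II(X).
$$
With $u_k=n\,r^{k-1}/\binom n{k+1}$, inequality \eqref{eq.ustat} becomes
$$
\II(S_n)\le d\,r\sum_{k=1}^{K-1}u_k+R\,u_K\,\II(X).
$$

Choose $K=\max\big(1,\lfloor n/(2R)\rfloor-1\big)$, so that $K-1\ge n/(2R)-3$. We have
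$$
u_1=\frac2{n-1},\qquad u_{k+1}=\frac{r(k+2)}{n-k-1}\,u_k.
$$
If $1\le k<K$, then $R(k+2)\le n/2$, and therefore $u_{k+1}\le u_k/2$. It follows that
$$
\sum_{k<K}u_k\le\frac4{n-1},\qquad u_K\le\frac{16\cdot2^{-n/(2R)}}{n-1}.
$$
This proves the bound for $\II$. For $\HH$, apply it to $X^t$ with the constant $R_t$ of \eqref{eq.propagation} and integrate. Here $\int_0^\infty(R_t-1)\,dt=(R-1)/2$, and $R\,2^{-n/(2R)}$ is increasing in $R$.
\end{proof}

\section{Applications}\label{S4}

\subsection{Stability of the Shannon--Stam inequality}

The deficit in \eqref{eq.stam},
$$
\delta_\lambda(X_1,X_2)=\lambda\,\HH(X_1)+(1-\lambda)\,\HH(X_2)-\HH\big(\sqrt\lambda\,X_1+\sqrt{1-\lambda}\,X_2\big),
$$
is unchanged when the same invertible linear map is applied to both vectors. Their covariances may therefore be normalized by $\Sigma_1+\Sigma_2=2\,\Id$.

For log-concave vectors, Eldan and Mikulincer \cite{EM} bounded the deficit from below by a multiple of $\HH(X_1)+\HH(X_2)$. Their constant depends on the Poincar\'e constants and on the smallest eigenvalues of the $\Sigma_i$. Bizeul \cite{Bi} obtained a constant of order $\lambda(1-\lambda)/R$ for isotropic log-concave vectors. The next theorem needs neither log-concavity nor a lower bound on the covariances.

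\begin{theorem}\label{thm.stam}
Let $X_1,X_2$ be independent centered random vectors of finite entropy, with $\Sigma_1+\Sigma_2=2\,\Id$ and $\CP(X_i)\le R$. For $\lambda\in(0,1)$,
$$
\delta_\lambda(X_1,X_2)\ge\frac{\lambda(1-\lambda)}{2R+1}\,\big(\HH(X_1)+\HH(X_2)\big).
$$
The same holds with $\II$ in place of $\HH$ throughout, when the Fisher informations are finite. If both vectors are isotropic, $2R+1$ may be replaced by $R+1$.
\end{theorem}

\begin{proof}
The normalization forces $R\ge1$ and is preserved by the flow, so we may again treat only $\II$. Let $a_1=\sqrt\lambda$, $a_2=\sqrt{1-\lambda}$ and $\zeta_i=\rho_i-X_i$. Put
$$
Q=\II(X_1)+\II(X_2)=\tr(J_1+J_2)-2d.
$$
By \eqref{eq.rules}, $\langle\zeta_i\rangle=a_i\,\Lambda(\Id-\Sigma_i-\sigma_i)$. Hence $Z=a_1\zeta_1+a_2\zeta_2$ represents $S=a_1X_1+a_2X_2$, and
$$
W=a_2\zeta_1+a_1\zeta_2+a_1\sigma_1\rho_2+a_2\sigma_2\rho_1
$$
satisfies $\langle W\rangle=a_1a_2\,\Lambda(2\,\Id-\Sigma_1-\Sigma_2)=0$. Orthogonality and Cauchy--Schwarz give
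$$
\E|Z|^2=\lambda\,\II(X_1)+(1-\lambda)\,\II(X_2),\qquad\E[Z\cdot W]=a_1a_2\,Q,
$$
$$
\E|W|^2\le Q+\tr(B_1J_2+B_2J_1).
$$
By \eqref{eq.key} and \eqref{eq.amgm},
$$
\tr(B_1J_2+B_2J_1)\le R\,\big(\tr(\Sigma_1J_2+\Sigma_2J_1)-2d\big).
$$
In the isotropic case the right-hand side is $RQ$. In general, \eqref{eq.key} implies $\tr(\Sigma_iJ_i)\ge d$, so that
$$
\tr(\Sigma_1J_2+\Sigma_2J_1)-2d=2\tr(J_1+J_2)-\tr(\Sigma_1J_1+\Sigma_2J_2)-2d\le2Q.
$$
Thus $\E|W|^2\le CQ$ with $C=2R+1$, or with $C=R+1$ in the isotropic case. Applying \eqref{eq.dual} to $Z-(a_1a_2/C)\,W$ gives
$$
\II(S)\le\E|Z|^2-\frac{\lambda(1-\lambda)}C\,Q,
$$
which is the claim.
\end{proof}

\subsection{Sums of log-concave vectors}

Let $X$ be isotropic and log-concave. By \cite{BKL}, $R$ may be taken to be a universal constant. The slicing theorem of Klartag and Lehec \cite{KL} bounds the density of $X$ by $C^d$, so $\HH(X)$ is at most a universal multiple of $d$. We combine these facts with Theorem~\ref{thm.expansion} and the bound $|\kappa|^2\le24R\,\HH(X)$, using $\HH(S_n)\le\HH(X)$ for $n\le2$.

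\begin{corollary}\label{cor.expansion}
There are universal $C,C'>0$ such that, for independent copies of any isotropic log-concave vector $X$ in $\R^d$ and any $n\ge1$,
$$
\Big|\HH(S_n)-\frac{|\kappa|^2}{12\,n}\Big|\le\frac C{n^2}\,\HH(X)\le\frac{C'd}{n^2}.
$$
\end{corollary}

If $X$ is symmetric, then $\kappa=0$ and $\HH(S_n)\le C'd/n^2$. A decay faster than $1/n$ for symmetric log-concave laws was obtained in \cite[Section 4]{CS}. The order $d/n^2$ is attained by the uniform measure on a cube, by additivity of entropy and the one-dimensional expansion of \cite{BCG}. By the inequalities of Pinsker and Talagrand, in the symmetric case the law of $S_n$ is within a universal multiple of $\sqrt d/n$ of $\gamma$, both in total variation and in the quadratic Wasserstein distance. Gaussian approximation of such sums therefore holds as soon as $n\gg\sqrt d$.

\end{document}
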